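# Solenoids with many critical points in one-parameter families of interval maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we show that a positive measure set of one-parameter families of real polynomials of degree $n+1$ contains infinitely renormalizable maps with all $n$ critical points in one solenoid, although each combinatorial type of such maps has codimension $n$. These maps form a set of Hausdorff dimension larger than $n-1$. All their critical points are quadratic, yet the renormalized families converge to $x\mapsto x^{2^n}+b$.

## 1. Introduction

Martens and Tresser [MT] proved that a piecewise affine interval map without flat pieces is never infinitely renormalizable. Smooth maps can be, and one would like to know which kinds of infinite renormalization are met when a single parameter is varied.

The usual rule is to count critical points. Each critical point in the attracting Cantor set contributes one unstable direction to the renormalization operator. One therefore expects to see the unimodal cascades with one parameter, the bimodal cascades of [MaT] and [MZ] only with two, and so on. The rule is correct for each individual combinatorial type. We show that it fails when all types are taken together: with positive probability, one parameter is enough for any number of critical points.

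We use the terminology of [MT]. A *cycle* of $f$ is a finite collection of pairwise disjoint closed intervals, each mapped into the next in cyclic order. The map is *infinitely renormalizable* if it has nested cycles $\mathcal I^1\supset\mathcal I^2\supset\dots$ with strictly increasing numbers of intervals. Their intersection is a *solenoid*. We call the solenoid *full* if it contains every critical point of $f$.

Let $\mathcal P_n$ be the space of real polynomials of degree at most $n+1$ with $f(1)=1$ and $f(-1)=(-1)^{n+1}$. It is an affine space of dimension $n$. Let $\mathcal S_n\subset\mathcal P_n$ consist of the maps which have $n$ distinct real critical points, necessarily quadratic, and a full solenoid.

**Theorem A.** *For every $n\ge2$ there is $\delta_n>0$ with the following property. Among the lines in $\mathcal P_n$ with any given direction, there is a set of positive $(n-1)$-dimensional Lebesgue measure of lines which meet $\mathcal S_n$ in a set of Hausdorff dimension at least $\delta_n$. Moreover*
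$$\dim_H\mathcal S_n\ge n-1+\delta_n .$$

By rigidity [KSS], a topological class in $\mathcal S_n$ contains only finitely many polynomials. So almost every line misses any given countable union of classes, for instance all those of eventually periodic type.

The lines of Theorem A also reproduce, to any precision, the bifurcations of a critical point of order $2^n$.

**Theorem B.** *The maps counted in Theorem A can be chosen so that each of them, say $f$, has the following property. There are holomorphic, asymptotically affine parametrizations $b\mapsto f_{k,b}$, $|b|<2$, of discs which shrink to $f$ in the complexified line, and integers $q_k$, such that $f_{k,b}^{q_k}$, affinely rescaled at a critical point, converges to*
$$x\mapsto x^{2^n}+b$$
*uniformly for $|x|\le 3/2$ and $|b|<2$.*

Both theorems are special cases of a local result.

**Definition 1.1.** Let $f_v$, for $v$ near $0\in\mathbb R^n$, be a real analytic family of maps with $n$ critical points $c_1,\dots,c_n$, all quadratic, and put $c_{n+1}=c_1$. The family is a *Misiurewicz unfolding* if

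- for each $j$, some iterate of $f_0$ maps $f_0(c_j)$, with non-zero derivative, to a repelling periodic point $z_j$;
- each $z_j$ is accumulated by points which are mapped to $c_{j+1}$, with non-zero derivative, by iterates of $f_0$;
- the $n$ signed distances from these iterates of the critical values of $f_v$ to the continuations of the $z_j$ form a coordinate system at $v=0$.

**Theorem C.** *Let $f_v$ be a Misiurewicz unfolding with $n\ge2$, and let $\pi$ be a real analytic submersion from a neighborhood of $0$ to $\mathbb R^{n-1}$. For a set of values of $\pi$ of positive measure, the fiber contains a set of positive $\delta_n$-dimensional Hausdorff measure of parameters for which $f_v$ has a full solenoid. At these parameters the conclusion of Theorem B holds along the fiber.*

The mechanism is as follows. Suppose that, after some renormalization, $c_j$ is mapped very close to $c_{j+1}$ for $j=1,\dots,n-1$. The return map then looks like $x^{2^n}+b$. The free parameter moves $b$, while the $n-1$ offsets by which the critical values miss the critical points stay almost frozen.

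Renormalizing along a return of $b$ with derivative $K$ magnifies the $j$-th offset by $|K|^{w_j}$, where $w_j=2^j/(2^n-1)$. In the same step, the free parameter can be used to replace one offset by a new one, which before magnification is about as small as $|K|^{-1}$. We reset the offsets in turn, and this keeps all of them small because
$$W=w_1+\dots+w_{n-1}=\frac{2^n-2}{2^n-1}<1. \tag{1.1}$$
Section 2 describes the maps close to $x^{2^n}+b$. Section 3 contains the inductive step, the Reset-Lemma. The theorems are proved in section 4.

The closest earlier work is Smania's [S], which extends Lyubich's hyperbolicity theorem [L] to multimodal maps. It shows that renormalization of bounded type with $n$ quadratic critical points has $n$ unstable directions, and that solenoids of bounded type have measure zero in generic families. The chains used below are a local form of his maps of type $n$. Finding small copies of a family near a Misiurewicz parameter is an idea from [EE] and [McM], and excluding the parameters with too close a return goes back to [J]. That a lamination of high codimension can behave like a hypersurface is familiar from the blenders of [BD].

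Unlike a blender, our construction gives a set of families of positive measure and not an open set. Our solenoids have unbounded combinatorics. We do not know whether either restriction can be removed.

## 2. Chains

Fix $n\ge2$ and put $N=n-1$, $D=2^n$. In sections 2 and 3, the positive constants $c,C$ and those implicit in $O(\cdot)$ and $\asymp$ depend only on $n$.

A *chain* is an $n$-tuple $p=(p_1,\dots,p_n)$ of maps
$$p_j(x)=a_j+\psi_j(x^2),\qquad \psi_j(0)=0,\quad\psi_j'(0)=1,$$
where $\psi_j$ is holomorphic on the disc of radius $4^D$ about $0$. We regard $p_j$ as a map from one copy of the plane, *frame $j$*, to frame $j+1$, with indices mod $n$. The numbers $a_1,\dots,a_N$ are the *offsets*. We write $b=a_n$ and $F=p_n\circ\dots\circ p_1$.

Chains are renormalized as follows. For each $j$ let $H_j$ be a composition of consecutive maps of the chain, possibly empty, from frame $j+1$ to itself. Assume that $K_j=H_j'(a_j)\neq0$. Choose $s_j\ne0$ with $s_{j+1}=K_js_j^2$ and put
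$$\hat p_j(x)=\frac{H_j(p_j(s_jx))}{s_{j+1}}. \tag{2.1}$$
If these maps are defined on large enough discs, they form a chain with $\hat a_j=H_j(a_j)/s_{j+1}$.

The equations for the $s_j$ reduce to $s_1^{D-1}\prod_jK_j^{2^{n-j}}=1$. For real $K_j$ they have a unique real solution, and this solution continues holomorphically under small relative changes of the $K_j$. If $\log|K_n|=\Lambda$ and $|\log|K_j||\le T$ for $j<n$, then
$$\log|s_{j+1}|=-w_j\Lambda+O(T),\qquad w_j=\frac{2^j}{D-1},\quad 0\le j\le N. \tag{2.2}$$

Our model for $F$ is the full unimodal map
$$Q(x)=x^D-\beta,\qquad\beta=2^{1/(D-1)}<3/2 .$$
It sends $0$ to $-\beta$ and then to the fixed point $\beta$, whose multiplier is $\lambda=2D$. Let $-\alpha$ be its negative fixed point and let $I=(-\alpha,\alpha)$.

The inverse branches $g_\pm(x)=\pm(x+\beta)^{1/D}$ map $\Omega=\mathbb C\setminus((-\infty,-\beta]\cup[\beta,\infty))$ univalently into itself. For $m\ge1$ put
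$$G_m=-g_+^m,\qquad h_{\pm m}=g_\pm\circ G_m .$$
Up to countable sets, the intervals $G_m(I)$ tile $(-\beta,-\alpha)$, and the intervals $h_e(I)$, $e\in\mathbb Z\setminus\{0\}$, tile $I$. The $h_e$ are the inverse branches of the first return map to $I$. Note that $h_{-1}(-\alpha)=-\alpha$ and $h_1(-\alpha)=\alpha$. For a word $u=e_1\dots e_r$ we write $h_u=h_{e_1}\circ\dots\circ h_{e_r}$ and $|u|=r$.

Linearization at $\beta$ gives
$$G_m=-\beta+\lambda^{-m}\big(\varphi+O(\lambda^{-m})\big)$$
on compact subsets of $\Omega$. Here $\varphi$ is univalent and has no zero in $\Omega$, and it is positive and decreasing on $(-\beta,\beta)$.

Let $U$ be a thin neighborhood of $\overline I$ for the hyperbolic metric of $\Omega$. Each $h_e$ maps $\overline I$ into itself and $\Omega$ into $\Omega\setminus\{0\}$. Hence the $h_e$ contract this metric by a uniform factor on a neighborhood of $\overline U$, and they map $U$ into a fixed compact subset of $U$. Together with the Koebe distortion theorem, this gives on $U$
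$$|h_u'|\asymp|h_u(I)|\le Ce^{-c|u|},\qquad |h_e|\asymp|h_e'|\asymp\lambda^{-|e|/D}. \tag{2.3}$$

A chain is *$\eta$-close to $Q$* if $|b+\beta|$, all $|\psi_j-\mathrm{id}|$ and all offsets are at most $\eta$ in modulus. In that case $F=Q+O(\eta)$ for $|x|\le3$.

**Lemma 2.1.** *There is $\eta_0>0$ such that the following holds for every chain $p$ which is $\eta$-close to $Q$, with $\eta\le\eta_0$. All objects depend holomorphically on $p$.*

1. *$F$ has fixed points $\beta^p=\beta+O(\eta)$ and $-\alpha^p=-\alpha+O(\eta)$. The map $F^m$ has an inverse branch $G^p_m=-\beta^p+O(2^{-m})$ on $U$. If $m\eta\le1$, then*
$$\lambda^m(G_m^p+\beta^p)=\varphi+O(m\eta+\lambda^{-m}),$$
*and the same estimate holds for the derivatives.*

2. *Suppose that the letters of $u$ satisfy $|e|\le M$ and that $|u|\eta\lambda^{2M}\le\eta_0$. Then $h_u$ continues to an inverse branch $h_u^p:U\to U$ of an iterate of $F$, and*
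$$h_u^p=h_u+O(\eta\lambda^M),\qquad (h_u^p)'=h_u'\,\big(1+O(|u|\eta\lambda^{2M})\big).$$
*Until its final step, the orbit from $h_u^p(x)$ to $x$ stays at distance at least $c\lambda^{-M}$ from $0$ in every frame.*

3. *Let $p$ be real and let $I^p=(-\alpha^p,\alpha^p)$. If two words are as in (2) and neither is a prefix of the other, then the corresponding intervals $h_u^p(I^p)$ are disjoint.*

*Proof.* The map $g_+$ sends a thin neighborhood of $[-\alpha,\beta]$, for the hyperbolic metric of $\mathbb C\setminus(-\infty,-\beta]$, compactly into itself. So it persists there as an inverse branch $g_+^p=g_++O(\eta)$ of $F$. Since $F$ is even, we can put $G^p_m=-(g^p_+)^m$. Now (1) follows from the holomorphic dependence of the Koenigs coordinate and the multiplier on $p$. By contraction, we also have $G^p_m=G_m+O(\eta)$.

By (2.3) and Rouché's theorem, the equation $F(x)=G^p_{|e|}(y)$ has a solution $h^p_e(y)=h_e(y)+O(\eta\lambda^{|e|})$ for $y$ in a neighborhood of $\overline U$. Cauchy's estimate gives $(h_e^p)'/h_e'=1+O(\eta\lambda^{2|e|})$ on $U$.

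Because the $h_e$ are uniform contractions, the errors in position along a word add up to a geometric series. Because $h_e''/h_e'$ is uniformly bounded on $U$, each letter contributes a relative error $O(\eta\lambda^{2M})$ to the derivative. In frame $1$ the orbit stays at distance at least $c\lambda^{-M/D}$ from $0$, and the other frames are reached by squaring, with errors $O(\eta)$. This proves (2).

For real $p$, the intervals $G^p_m(I^p)$ are disjoint and lie in $(-\beta^p,-\alpha^p)$. So the intervals $h^p_e(I^p)$ with $|e|\le M$ are disjoint and lie in $I^p$. This gives (3). ∎ (Lemma 2.1)

## 3. Renormalization

Fix a small $\rho>0$, depending only on $n$. Put
$$\Delta=\{z\in\mathbb C:|z|<2\rho\},\qquad \mathcal C=(-\rho,\rho)^N .$$
For an integer $k$, let $i(k)\in\{1,\dots,N\}$ be congruent to $k$ mod $N$, and let $L_k=w_{i(k)}k^6$. Step $k$ will reset the offset with index $i(k)$, using a return whose derivative is about $e^{L_k}$.

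**Definition 3.1.** A *$k$-window* is a holomorphic family of chains $p(\xi,b)$, for $\xi\in\Delta^N$ and $|b|<2$, which is real for real parameters and has $a_n=b$, together with real numbers $t_1,\dots,t_N$, such that the following hold.

- **(W1)** $|\psi_j-\mathrm{id}|\le e^{-k^5}$ for all $j$.
- **(W2)** For $0\le\nu<N$ and $j=i(k+\nu)$,
$$a_j=-e^{-t_j}\big(1+\xi_j+E_j(\xi,b)\big),\qquad |E_j|\le(N-\nu)\,e^{-(k+\nu)^3}.$$
- **(W3)** $k^4\le t_{i(k)}\le2k^4$, and the numbers $\tau_\nu=t_{i(k+\nu)}/w_{i(k+\nu)}$ satisfy
$$|\tau_\nu-\tau_{\nu-1}-L_{k+\nu-1}|\le(N-\nu)\,k^5,\qquad 1\le\nu<N .$$

Each value of $\xi$ labels a one-parameter family, with parameter $b$. Condition (W3) says that the offsets are queued, and that the one with index $i(k)$ is due.

We write $\varepsilon$ for any quantity which is $O(e^{-ck^4})$ uniformly in all variables, and $X\doteq Y$ for $X=Y(1+\varepsilon)$. Multiplying an $\varepsilon$ by $e^{Ck^2}$ gives another $\varepsilon$.

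**Reset-Lemma 3.2.** *There is $\gamma>0$ such that the following holds for all large $k$. Take a $k$-window $p$ and a word $\omega$ of length $\lfloor\gamma k^6\rfloor$ in the letters $\pm2$. Then there are finitely many $(k+1)$-windows $\hat p$, called the children. Each child comes with a holomorphic map*
$$(\hat\xi,\hat b)\mapsto(\xi,b)=\big(\Phi(\hat\xi),\,b(\hat\xi,\hat b)\big),$$
*real for real parameters, with these properties.*

- **(a)** *The chain $p(\xi,b)$ is $\varepsilon$-close to $Q$, and $|b|<\beta^p$ for real parameters. The chain $\hat p(\hat\xi,\hat b)$ is a renormalization (2.1) of $p(\xi,b)$, with $|s_j|\le e^{-ck^6}$ for all $j$ and $H_n\neq\mathrm{id}$. The inverse branch of $H_j$ through $a_j$ is defined on the disc $|x|\le4^D|s_{j+1}|$. The successive pullbacks of this disc along $H_j$ stay at distance at least $e^{-Ck^4}$ from $0$.*
- **(b)** *The maps $\Phi$ send $\mathcal C$ diffeomorphically onto disjoint subsets of $\mathcal C$, which cover all but a fraction $O(e^{-ck^2})$ of it. The Jacobian of each $\Phi$ is constant up to a factor $1+O(e^{-k^3})$.*
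- **(c)** *We have $\partial b/\partial\hat b\doteq\theta$, for a constant $\theta$ with $e^{-Ck^6}\le|\theta|\le e^{-ck^6}$.*
- **(d)** *If real parameters of two children, belonging to different words $\omega$, give the same $\xi$, then they give values of $b$ at least $e^{-Ck^6}$ apart.*

*Proof.* Write $i=i(k)$, $a=a_i$, $t=t_i$, $d=2^i$ and $d'=D/d$. Split $F=B\circ A$, where
$$A=p_i\circ\dots\circ p_1,\qquad B=p_n\circ\dots\circ p_{i+1}.$$
By (W3), $t_j\ge ck^6$ for $j\ne i$. Hence, for $|x|\le1$,
$$A(x)=x^d+a+O(e^{-k^5}),\qquad B(x)=x^{d'}+b+O(e^{-k^5}). \tag{3.1}$$
In particular $A$ has a simple zero $z\doteq(-a)^{1/d}$. It is positive for real parameters, and $z=\varepsilon$.

The points $b$ and $B(a)$ are very close to each other. We let them separate near the fixed point $\beta^p$, and then send $B(a)$ to $z$.

Fix $R>0$ such that $4R<\alpha$ and the closed disc of radius $4R$ about $0$ lies in $U$. For $0<\kappa\le\kappa_0$, $|X-1|\le3\rho$ and $|y|\le 2R$, put
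$$S_0(X,y)=\varphi^{-1}\big(\varphi(y)+\kappa X^{d'}\big),\qquad y_0(X)=\varphi^{-1}\big(\varphi(0)-\kappa X^{d'}\big).$$
We fix $\kappa_0$ so small that $|S_0|<3R$ and $|y_0|<R$. Then $S_0$ is univalent in $y$ and vanishes at $y_0(X)$. The map $y_0$ is univalent because $\rho$ is small.

Choose $m$ so that
$$\kappa=\lambda^me^{-d't}\in(\kappa_0/\lambda,\kappa_0].$$
Then $m\asymp k^4$ and $|y_0'|\asymp1$. Put
$$X(\xi)=1+\xi_i+E_i(\xi,-\beta)=1+\xi_i+O(e^{-k^3}).$$

**Claim 1.** *For $\xi\in\Delta^N$ and $|y|\le2R$, the equation $b=G_m^{p(\xi,b)}(y)$ has a holomorphic solution $b=-\beta+\varepsilon$, and*
$$\frac{\partial b}{\partial y}\doteq\frac{\lambda-1}{\lambda-2}\,\lambda^{-m}\varphi'(y). \tag{3.2}$$
*For this $b$ we have $B(a)=G^p_m(z+S)$, where*
$$S(\xi,y)=S_0(X(\xi),y)+\varepsilon .$$
*The function $S(\xi,\cdot)$ has a unique zero $y^*(\xi)=y_0(X(\xi))+\varepsilon$.*

*Proof.* Let $\beta(b)$ be the fixed point of $x^D+b$ near $\beta$. For $b$ in a fixed small disc about $-\beta$, Lemma 2.1(1) and (3.1) give
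$$b-G^p_m(y)=b+\beta(b)+\varepsilon .$$
The function $b+\beta(b)$ vanishes at $-\beta$, with derivative $(\lambda-2)/(\lambda-1)$. Rouché's theorem gives the solution, and the corresponding chain is $\varepsilon$-close to $Q$. Cauchy's estimate and Lemma 2.1(1) give (3.2).

Cauchy's estimate for $E_i$ in the variable $b$ shows that $a\doteq-e^{-t}X(\xi)$. Since $d'$ is even, (3.1) gives
$$B(a)=-\beta^p+\lambda^{-m}\big(\varphi(y)+\kappa X(\xi)^{d'}+\varepsilon\big).$$
The remaining statements follow from Lemma 2.1(1) and Rouché's theorem. ∎ (Claim 1)

From now on we use $(\xi,y)$ as parameters. All words below have length $O(k^6)$ and letters $|e|\le k^2$. For such words Lemma 2.1(2) gives
$$h^p_u=h_u+\varepsilon,\qquad (h^p_u)'\doteq h_u'\qquad\text{on }U. \tag{3.3}$$
By Cauchy's estimate, the derivatives of $h^p_u(x)$ with respect to $y$ and $\xi_i$ are $\varepsilon$ for $|y|\le3R/2$ and $|\xi_i|\le3\rho/2$.

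We now cut $\mathcal C$ into slabs, according to the position of $y^*(\xi)$. Put
$$\sigma=w_i(\tau_{N-1}+L_{k+N-1}).$$
By (W3) and (1.1),
$$\sigma=Ww_ik^6+O(k^5). \tag{3.4}$$

Let $J\subset I$ be the image under $y_0$ of the real interval $|X-1|\le\rho-e^{-k^2}$. Call a word $u$ *good* if

- $|h_u(I)|\le e^{-\sigma}$, and no proper prefix of $u$ has this property;
- its letters satisfy $|e|\le k^2$;
- $h_u(I)\subset J$.

By (2.3), a good word has length $O(k^6)$ and satisfies $|h_u(I)|\ge e^{-\sigma-Ck^2}$. Also by (2.3), the points of $I$ which have a letter $|e|>k^2$ among their first $Ck^6$ letters form a set of measure $O(k^6\lambda^{-k^2/D})$. So the intervals $h_u(I)$ with $u$ good cover $J$, up to measure $O(e^{-ck^2})$.

There will be one child for each good word $u$ and each of the numbers
$$r=\frac{1-e^{-k^2}}{1+\rho}\Big(\frac{1-\rho}{1+\rho}\Big)^{q}\,|h_u(I)|,\qquad q=0,1,\dots,k^2 .$$
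Note that $\log r=-\sigma+O(k^2)$.

Let $x_u\in\{-\alpha,\alpha\}$ be the point which $h_u$ sends to the left endpoint of $h_u(I)$. For $\hat\xi_i\in\Delta$ define $Y$ by
$$h_u(Y)=h_u(x_u)+r(1+\hat\xi_i). \tag{3.5}$$
By Koebe's theorem $Y\in U$, since $\rho$ is small. As $\hat\xi_i$ runs over $(-\rho,\rho)$ and $r$ over its values, the points (3.5) fill disjoint intervals. These cover all but a fraction $O(e^{-ck^2})$ of $h_u(I)$. The corresponding points $Y\in I$ stay at distance at least $e^{-Ck^2}$ from $\partial I$.

Put $y_u=h_u(0)$ and $X_u=y_0^{-1}(y_u)$. Define $\xi=\Phi(\hat\xi)$ by $\xi_j=\hat\xi_j$ for $j\neq i$, and by
$$y^*(\xi)=h_u^{p^*}(Y),\qquad\text{where }p^*=p(\xi,y^*(\xi)). \tag{3.6}$$

**Claim 2.** *The maps $\Phi$ are well defined and holomorphic on $\Delta^N$, they satisfy (b), and $X(\Phi(\hat\xi))=X_u+\varepsilon$.*

*Proof.* The left side of (3.6) is $y_0(1+\xi_i)+O(e^{-k^3})$, and the right side is $y_u+\varepsilon$. By Rouché's theorem there is a unique solution $\xi_i=X_u-1+O(e^{-k^3})$. It is real for real $\hat\xi$, and $|\xi_i|<\rho$ by the choice of $J$. Claim 1 gives $X(\xi)=X_u+\varepsilon$.

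Differentiating (3.6), and using (3.3) and (3.5), we get
$$\frac{\partial\xi_i}{\partial\hat\xi_i}=\frac r{y_0'(X_u)}\big(1+O(e^{-k^3})\big).$$
This is the Jacobian of $\Phi$. In particular $\Phi$ is injective on $\mathcal C$.

For $\hat\xi\in\mathcal C$ we have $Y\in I^{p^*}$. So by Lemma 2.1(3) and (3.6), the point $\xi$ determines $u$ and $Y$, and hence also $r$. The sets $\Phi(\mathcal C)$ are therefore disjoint.

Sum their measures first over $r$ and then over $u$. The fraction of $\mathcal C$ which they cover is
$$\frac{1-O(e^{-ck^2})}{2\rho}\sum_{u\text{ good}}\frac{|h_u(I)|}{|y_0'(X_u)|}=1-O(e^{-ck^2}).$$
∎ (Claim 2)

Fix $u$ and $r$. We extend $u$ to a word $\tilde u$, defined by
$$h_{\tilde u}=h_u\circ h_{\pm1}\circ h_{-1}^{\,l}\circ h_\omega .$$
The sign is that of $x_u$. The integer $l$ will be chosen below, with $\gamma k^6\le l\le Ck^6$.

For $\hat\xi\in\Delta^N$ and $|Z|\le e^{-k^5}$, let $\xi=\Phi(\hat\xi)$ and let $y$ solve
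$$y=h_{\tilde u}^{p(\xi,y)}(Z). \tag{3.7}$$
By (3.3) and Rouché's theorem, the solution is unique and $y=y_u+\varepsilon$.

At these parameters we renormalize with the following transitions:

- $H_i=A\circ F^m\circ B$;
- $H_n$ is the iterate of $F$ which has $G_m^p\circ h^p_{\tilde u}$ as an inverse branch, so that $H_n(b)=Z$;
- $H_j=\mathrm{id}$ for all other $j$.

**Claim 3.** *There are real constants $\bar K_i>0$, $\bar c>0$ and $\bar K_n$ such that, for all $\hat\xi$ and $Z$,*
$$K_i\doteq\bar K_i,\qquad K_n\doteq\bar K_n,\qquad H_i(a)\doteq-\bar c\,r\,(1+\hat\xi_i).$$
*The first two constants do not depend on $l$, and their logarithms are $O(k^4)$. The third is*
$$\bar K_n=\frac{\lambda^m}{\varphi'(y_u)\,h_{\tilde u}'(0)} .$$

*Proof.* The statement about $K_n$ follows from Lemma 2.1(1) and (3.3).

Subtract (3.6) from (3.7). The derivative of $h^p_{\tilde u}(Z)$ with respect to the parameter $y$ is $\varepsilon$, so
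$$y-y^*\doteq h^{p^*}_{\tilde u}(Z)-h_u^{p^*}(Y).$$
Since $l\ge\gamma k^6$, the tail of $\tilde u$ sends $Z$ to $x_u+\varepsilon$. By (3.3), the right side therefore equals $h_u(x_u)-h_u(Y)+\varepsilon|h_u(I)|$. As $|h_u(I)|\le re^{Ck^2}$, equation (3.5) gives
$$y-y^*\doteq-r(1+\hat\xi_i).$$

On the segment from $y^*$ to $y$ we have $\partial S/\partial y\doteq\varphi'(y_u)/\varphi'(0)$, by Claim 1. Hence
$$S\doteq-\frac{\varphi'(y_u)}{\varphi'(0)}\,r\,(1+\hat\xi_i)=O(e^{-ck^6}).$$
By Claim 2 we have $a\doteq\bar a$ and $z\doteq\bar z$, where
$$\bar a=-e^{-t}X_u,\qquad \bar z=(-\bar a)^{1/d}.$$
Now $H_i(a)=A(z+S)$ and $K_i=A'(z+S)\,B'(a)/(G^p_m)'(z+S)$. So by (3.1) we can take
$$\bar c=d\,\bar z^{\,d-1}\frac{\varphi'(y_u)}{\varphi'(0)},\qquad
\bar K_i=d\,\bar z^{\,d-1}\,\frac{d'\,\bar a^{\,d'-1}\lambda^m}{\varphi'(0)} .$$
Both are positive, because $\varphi'<0$, $\bar a<0$ and $d'$ is even. ∎ (Claim 3)

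Put $\Lambda=\log|\bar K_n|$. Let $\bar s_j$ be the real scaling factors which belong to $\bar K_i$, $\bar K_n$ and $\bar K_j=1$ for the other $j$. The true scaling factors satisfy $s_j\doteq\bar s_j$. Also $\bar s_{j+1}>0$ for $1\le j\le N$.

Define
$$\hat t_j=t_j+\log\bar s_{j+1}\quad(j\ne i),\qquad \hat t_i=-\log(\bar c\,r)+\log\bar s_{i+1}.$$
By (2.2),
$$\hat t_j=t_j-w_j\Lambda+O(k^4)\quad(j\neq i),\qquad\hat t_i=\sigma-w_i\Lambda+O(k^4). \tag{3.8}$$

**Claim 4.** *If $\gamma$ is small, then $l$ can be chosen so that $\Lambda=w_ik^6+O(k^5)$ and the numbers $\hat t_j$ satisfy (W3) for $k+1$.*

*Proof.* Let $j=i(k+1)$. Then
$$\hat t_j=w_j\big(w_ik^6-\Lambda\big)+O(k^5). \tag{3.9}$$
For $N\ge2$ this follows from (3.8) and $\tau_1=L_k+O(k^5)$. For $N=1$ it follows from (3.8) and (3.4), because then $j=i$ and $W=w_i$.

At $l=\lceil\gamma k^6\rceil$, (2.3) and (3.4) give
$$\Lambda\le(Ww_i+C\gamma)k^6+O(k^5).$$
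Here we use $W<1$: for small $\gamma$, (3.9) now gives $\hat t_j\ge ck^6$.

When $l$ increases by one, $\Lambda$ and $\hat t_j$ change by $O(1)$. Moreover $\Lambda\ge cl-C$. So there is a least $l\ge\gamma k^6$ with $\hat t_j\le2(k+1)^4$. It satisfies $l\le Ck^6$ and $\hat t_j\ge(k+1)^4$. Equation (3.9) gives the stated value of $\Lambda$.

It remains to check the differences in (W3), which occur only if $N\ge2$. For $1\le\nu\le N-2$, (3.8) gives
$$\hat\tau_\nu-\hat\tau_{\nu-1}=\tau_{\nu+1}-\tau_\nu+O(k^4).$$
This differs from $L_{k+\nu}$ by at most $(N-\nu-1)k^5+O(k^4)$, which is allowed. Finally,
$$\hat\tau_{N-1}-\hat\tau_{N-2}=\sigma/w_i-\tau_{N-1}+O(k^4)=L_{k+N-1}+O(k^4).$$
∎ (Claim 4)

We can now define the child. By (2.2) and Claim 4, $|s_j|\le e^{-ck^6}$ for all $j$. The last critical value of the new chain is $\hat b=Z/s_1$, and $s_1\doteq\bar s_1$. So Rouché's theorem gives $Z$ as a holomorphic function of $(\hat\xi,\hat b)$ for $|\hat b|<2$, and
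$$\partial Z/\partial\hat b\doteq\bar s_1 .$$

The map $H_n$ is univalent on a disc of radius $c/|K_n|$ about $b$, and $s_n^2=s_1/K_n$. The map $H_i$ is univalent on a disc of radius $e^{-Ck^4}$ about $a$, by (3.1) and Lemma 2.1(1). Hence, by Koebe's theorem, (2.1) defines a chain with $\hat\psi_j=\mathrm{id}+O(e^{-ck^6})$ for all $j$. This is (W1) for $k+1$.

The new offsets are
$$\hat a_j=-e^{-\hat t_j}(1+\hat\xi_j+E_j+\varepsilon)\quad(j\ne i),\qquad\hat a_i=-e^{-\hat t_i}(1+\hat\xi_i+\varepsilon).$$
Since $|\varepsilon|\le e^{-(k+N)^3}$ for large $k$, they satisfy (W2) for $k+1$. So the child is a $(k+1)$-window.

It remains to check (a), (c) and (d).

*Property (a).* For real parameters $b=G^p_m(y)\in(-\beta^p,0)$. The discs of univalence above show that the inverse branches are defined as stated. The pullbacks along $H_n$ stay away from $0$ by Lemma 2.1. Those along $H_i$ have diameter at most $e^{-ck^6}$ and follow the orbit of $a$. This orbit comes close to $0$ only along $B$ and along the final $A$. There it is close, in ratio, to powers of $a$ and of $z$, all of modulus at least $e^{-Ck^4}$.

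*Property (c).* Multiply (3.2) by $\partial y/\partial Z\doteq h'_{\tilde u}(0)$ and by $\partial Z/\partial\hat b\doteq\bar s_1$.

*Property (d).* The maps $\Phi$ do not depend on $\omega$, so the two children have the same $u$. Their words $\tilde u_1$ and $\tilde u_2$ are not prefixes of one another. Let $y_1,y_2$ be the two solutions of (3.7), and let $p=p(\xi,y_1)$. As in Claim 3,
$$y_1-y_2\doteq h^p_{\tilde u_1}(Z_1)-h^p_{\tilde u_2}(Z_2).$$
Both $Z_1$ and $Z_2$ are real and close to $0$. So Lemma 2.1(3) and (2.3) give
$$|y_1-y_2|\ge c|h_{\tilde u_1}(I)|\ge e^{-Ck^6}.$$
Now (d) follows from (3.2). ∎ (Lemma 3.2)

## 4. Parameters

Let $f_v$ and $\pi$ be as in Theorem C. Choose local coordinates $\chi_j$ at the critical points, real and analytic in all variables, such that $f_v=f_v(c_j)\pm\chi_j^2$ near $c_j$. A chain *represents* $f_v$ if, in coordinates which are constant multiples of the $\chi_j$, each $p_j$ is an iterate of $f_v$ from a neighborhood of $c_j$ to a neighborhood of $c_{j+1}$. This property passes to renormalizations.

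Suppose that a real chain $p$ is close to $Q$ and that $|b|<\beta^p$. Put
$$\beta_1=\beta^p,\qquad \beta_{j+1}=p_j(\beta_j),\qquad J_j=[-\beta_j,\beta_j].$$
Then $p_j(J_j)\subset J_{j+1}$ for all $j$.

If $p$ represents $f_v$, we regard $J_j$ as an interval about $c_j$. We say that $p$ *carries a cycle* if each $J_{j+1}$ pulls back diffeomorphically, along the iterate $p_j$, to an interval containing $f_v(J_j)$, and if none of the intermediate pullbacks meets $J_1\cup\dots\cup J_n$.

In that case the $J_j$ and their pullbacks form a cycle. Indeed, they are mapped into one another in cyclic order. If two of them met, so would their successors, and eventually some $J_j$ would meet another member. This cycle contains all the critical points.

**Lemma 4.1.** *For every large $k_0$ there are a $k_0$-window and a holomorphic map $(\xi,b)\mapsto v$ such that $p(\xi,b)$ represents $f_v$, with the following properties.*

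- *The map is a diffeomorphism from $\mathcal C\times(-2,2)$ onto an open set of real parameters.*
- *The value $\pi(v)$ depends only on $\xi$, through a diffeomorphism.*
- *Every real chain of the window which is close to $Q$ and has $|b|<\beta^p$ carries a cycle.*

*Proof.* Let $\lambda_j(v)$ be the multiplier of the continuation of $z_j$. Transport the linearizing coordinate at $z_j$ back to a neighborhood of $f_0(c_j)$, and let $v_j$ be the position of $f_v(c_j)$ in this coordinate. By Definition 1.1, $(v_1,\dots,v_n)$ is a coordinate system. After a cyclic relabeling, we may assume that $dv_n$ does not vanish on the fibers of $\pi$.

Pull a neighborhood of $c_{j+1}$ back into a small linearization domain of $z_j$, then $m$ times around the periodic orbit, and then to the neighborhood of $f_0(c_j)$. In our coordinates this inverse branch is
$$x\mapsto\lambda_j(v)^{-m}\,\Gamma_j(x,v),$$
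where $\Gamma_j$ is univalent in $x$ near $0$.

For $j<n$ we fix a large $m$. The functions $v_j-\lambda_j^{-m}\Gamma_j(0,v)$, $j<n$, and $v_n$ then have a common zero $v^*$ near $0$, and they form a coordinate system there. The corresponding iterates from $c_j$ to $c_{j+1}$ are even functions
$$x\mapsto e_j(v)+K_j(v)x^2+\dots,\qquad e_j(v^*)=0,\quad K_j(v^*)\neq0 .$$
The functions $(e_1,\dots,e_N,v_n)$ also form a coordinate system at $v^*$. Compose $\pi$ with a local diffeomorphism so that $\pi=(e_1,\dots,e_N)$ on $\{v_n=0\}$. Then $(\pi,v_n)$ is a coordinate system, and
$$e_j=\pi_j+O(v_n).$$

For $j=n$ we take $m'$ turns and let $m'\to\infty$. The critical value $Z$ of the iterate from $c_n$ to $c_1$ is determined by
$$v_n=\lambda_n(v)^{-m'}\,\Gamma_n(Z,v). \tag{4.1}$$
Suppose that $v-v^*$ and $Z$ are exponentially small in $m'$. Then the quadratic coefficients are $K_j=\bar K_j(1+o(1))$. Here $\bar K_j=K_j(v^*)$ for $j<n$, and $\bar K_n$ is a fixed non-zero multiple of $\lambda_n(v^*)^{m'}$. By (2.2), the real scaling factors satisfy $|\bar s_{j+1}|\asymp|\bar K_n|^{-w_j}$, with constants independent of $m'$.

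Choose numbers $t_j$ which satisfy (W3) for $k_0$, and put
$$\pi_j=-\bar s_{j+1}\,e^{-t_j}(1+\xi_j).$$
By Rouché's theorem, solve (4.1) for $v_n$, and then solve $Z=s_1b$ for $Z$. Both $v-v^*$ and $Z$ are exponentially small, and $\partial v_n/\partial b\ne0$.

Since $w_j<1$, we have $v_n=O(|\bar K_n|^{-1})=o(\bar s_{j+1})$. So the offsets of the rescaled iterates are
$$a_j=e_j/s_{j+1}=-e^{-t_j}\big(1+\xi_j+o(1)\big).$$
All $s_j$ tend to $0$, so $\psi_j\to\mathrm{id}$ by Koebe's theorem. For large $m'$ we therefore have a $k_0$-window.

Finally, the intervals $J_j$ shrink to the critical points as $m'\to\infty$, while their intermediate pullbacks stay at a definite distance from the critical points. This gives the last property. ∎ (Lemma 4.1)

*Proof of Theorem C.* Start with the window of Lemma 4.1, for a large $k_0$. Let $\Sigma$ be the space of sequences $\underline\omega=(\omega_k)_{k\ge k_0}$, where $\omega_k$ is a word of length $\lfloor\gamma k^6\rfloor$ in the letters $\pm2$. Give $\Sigma$ the uniform product probability.

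For $\underline\omega\in\Sigma$, apply the Reset-Lemma with $\omega_{k_0}$ to the initial window, then with $\omega_{k_0+1}$ to all its children, and so on. Compositions of the maps $\Phi$ identify the real cubes of each generation with disjoint open subsets of the initial cube $\mathcal C$. Let $\mathcal G(\underline\omega)$ be the set of $\xi\in\mathcal C$ which lie in such a subset in every generation.

**Claim 1.** *The set $\mathcal G(\underline\omega)$ has at least half the measure of $\mathcal C$.*

*Proof.* By (b), the Jacobian of any composition of the maps $\Phi$ varies by a factor at most $\prod_{k\ge k_0}(1+Ce^{-k^3})\le2$. So step $k$ removes a fraction $O(e^{-ck^2})$ of what is left. For large $k_0$ these fractions add up to less than $1/2$. ∎ (Claim 1)

Let $\xi\in\mathcal G(\underline\omega)$. It selects one window in each generation, and a real label $\xi_k$ in that window. By (a) and (c), the interval $[-3/2,3/2]$ of the parameter $\hat b$ of each window is contracted into the interval $[-3/2,3/2]$ of its parent. These nested intervals determine a point $b(\xi,\underline\omega)$ in the initial window, and hence a parameter $v$.

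**Claim 2.** *The map $f_v$ has a full solenoid, and the conclusion of Theorem B holds along its fiber.*

*Proof.* For each $k\ge k_0$, the map $f_v$ is represented by a real chain $p^{(k)}$ of the selected $k$-window. By (a), this chain is close to $Q$ and has $|b|<\beta^p$. The first of these chains carries a cycle, by Lemma 4.1.

Suppose that $p^{(k)}$ carries a cycle $\mathcal I^k$. The intervals $\hat J_j$ of $p^{(k+1)}$ lie in the $J_j$ and have relative size $O(e^{-ck^6})$. By (a), $\hat J_{j+1}$ pulls back diffeomorphically along $H_j$. These pullbacks lie in the intervals $J_1,\dots,J_n$, and they avoid $\hat J_1,\dots,\hat J_n$. Between two consecutive frames we pull back further inside the non-critical intervals of $\mathcal I^k$.

So $p^{(k+1)}$ carries a cycle $\mathcal I^{k+1}\subset\mathcal I^k$. It has more intervals than $\mathcal I^k$, since $H_n\neq\mathrm{id}$. All these cycles contain every critical point, so the solenoid is full.

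Now fix the label $\xi_k$ in the $k$-window and let its parameter $b$ vary. This gives a holomorphic disc in the complexified fiber. By (W1) and (W2), the return map on this disc is $x^D+b+O(e^{-k^4})$ for $|x|\le2$. The scale tends to $0$, so the coordinate $\chi_1$ may be replaced by an affine one.

It remains to see that the parametrizations are asymptotically affine. By (c), the map from the parameter of the $k$-window to that of the initial window has a derivative which is constant up to a bounded factor on $|b|<2$. The next window is sent, with derivative $\doteq\theta$, into a disc of radius $\varepsilon$ about $-\beta$. By Cauchy's estimate, the derivative of the composition is constant up to a factor $1+o(1)$. The discs shrink to a point, so the last fixed holomorphic map $b\mapsto v$ does not affect this. ∎ (Claim 2)

The set of pairs $(\xi,\underline\omega)$ with $\xi\in\mathcal G(\underline\omega)$ is a countable intersection of open sets. By Claim 1 and Fubini's theorem, the set
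$$\Sigma_\xi=\{\underline\omega:\xi\in\mathcal G(\underline\omega)\}$$
has positive probability for all $\xi$ in a set of positive measure.

**Claim 3.** *There is $\delta_n>0$ such that, for each of these $\xi$, the set $\{b(\xi,\underline\omega):\underline\omega\in\Sigma_\xi\}$ has positive $\delta_n$-dimensional Hausdorff measure.*

*Proof.* Suppose that two sequences in $\Sigma_\xi$ first differ at step $k$. They select the same $k$-window and the same label in it. By (d), their parameters in that window are at least $e^{-Ck^6}$ apart. By (c), their parameters in the initial window are then at least $e^{-C_1k^7}$ apart, where $C_1$ depends only on $n$.

Let $\mu$ be the image under $b(\xi,\cdot)$ of the probability restricted to $\Sigma_\xi$. Take a short interval $T$, and choose $k$ with
$$e^{-C_1(k+1)^7}\le|T|<e^{-C_1k^7}.$$
All sequences which are sent into $T$ agree up to step $k$. So
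$$\mu(T)\le\prod_{j=k_0}^k2^{-\lfloor\gamma j^6\rfloor}\le|T|^{\delta_n},\qquad\delta_n=\frac{\gamma\log2}{8C_1},$$
once $T$ is short enough. Since $\mu\ne0$, the claim follows. ∎ (Claim 3)

By Lemma 4.1, a positive measure set of labels $\xi$ corresponds to a positive measure set of fibers of $\pi$, and $b$ is a smooth coordinate on each of them. So Claims 2 and 3 give the theorem. ∎ (Theorem C)

*Proof of Theorems A and B.* Let $f_0\in\mathcal P_n$ be the Chebyshev polynomial of degree $n+1$. Its $n$ critical points are quadratic. Its critical values $\pm1$ are repelling fixed points, or are mapped to one with non-zero derivative. The preimages of each critical point are dense in $[-1,1]$. Their orbits meet no critical point on the way, because the postcritical set is contained in $\{-1,1\}$.

The points $\pm1$ have the same images for all maps in $\mathcal P_n$. A tangent vector to $\mathcal P_n$ is a polynomial of degree at most $n+1$ which vanishes at $\pm1$. It moves the critical values by its values at the critical points. If these all vanish, it has $n+2$ zeros and is zero. So $\mathcal P_n$ is a Misiurewicz unfolding at $f_0$.

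Apply Theorem C, taking for $\pi$ the linear projection along the given direction. This proves Theorem B and the first statement of Theorem A.

For the second statement we use the slicing inequality [M, Theorem 7.7]. For every set $E\subset\mathbb R^n$ and every Lipschitz map $\pi:E\to\mathbb R^{n-1}$,
$$\int^*\mathcal H^{\delta}\big(E\cap\pi^{-1}(y)\big)\,dy\le \mathrm{const}\cdot\mathcal H^{\,n-1+\delta}(E).$$
For $E=\mathcal S_n$ and $\delta=\delta_n$ the left side is positive. Hence $\dim_H\mathcal S_n\ge n-1+\delta_n$. ∎ (Theorems A and B)
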